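# Asymptotic Bethe Ansatz for the Toda Chain from Separation of Variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** The asymptotic Bethe ansatz proposed by Sutherland predicts the spectrum of the closed quantum Toda chain from its two-body phase shift, although the eigenfunctions are not of Bethe form. We prove it at every density. The eigenstates are in bijection with the Bethe quantum numbers. Their rapidities are real, and agree with solutions of the Bethe equations up to errors that are exponentially small in the number of particles, uniformly over the whole spectrum. Sutherland's formula for the ground state energy follows, as does the Yang–Yang variational formula for thermal and generalised Gibbs ensembles. The main tool is the unitary transformation that maps products of solutions of the Baxter equation to eigenfunctions.

**Contents.** 1 Introduction · 2 Asymptotic Bethe ansatz · 3 The SoV transformation · 4 Outline of the proof · 5 Variation of the coupling · 6 Thermodynamic limit

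## 1 Introduction

The asymptotic Bethe ansatz was applied to the quantum Toda chain by Sutherland in 1978 [Su]. It takes the scattering phases of the open chain, imposes periodicity as if the particles were far apart, and claims that the result is exact for long chains at any density. Combined with the method of Yang and Yang [YY], it predicts the free energy [HM] and underlies the generalised hydrodynamics of the model [Sp].

The proposal contains two assumptions. The first is that the Bethe equations become accurate when the number $N$ of particles grows. They are not exact at finite $N$ [FF], and at fixed density there is no region where the particles are free. The second is that each set of quantum numbers labels exactly one eigenstate.

Exact quantisation conditions for finite $N$ are known [Gu, PG, NS, KT], and the ansatz has been compared with other approximations in [SS]. As far as we know, neither assumption has been proved, and neither have the resulting formulae for the ground state energy and the free energy. Rigorous results of this kind exist for models with Bethe eigenfunctions, such as the Bose gas [DLP] and the six-vertex model [DKKMT], and for the classical Toda chain [GM]. Our goal is to prove both assumptions and both formulae.

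We follow the strategy by which Ambrosino and Teschner [AT] treat the analytic Langlands correspondence. A unitary Separation of Variables (SoV) transformation makes an equation in one variable both necessary and sufficient for being an eigenvalue. Unitarity then turns hard questions about eigenfunctions into elementary estimates on products of functions of one variable. In [AT] this settles square-integrability. Here it shows that eigenstates can neither merge nor disappear when the density changes, so that they can be counted in the dilute limit. For the Toda chain the transformation itself is known, and we quote it in Theorem 5.

The new analytic input is that the separated wave-function has only real zeros. This pattern is expected from the semiclassical analysis in [Sm], and our proof adapts the usual argument for the reality of Bethe roots of the Bose gas [KBI]. It implies that all corrections to the Bethe equations are governed by one function which is bounded by $1$ in the upper half-plane. The passage to the free energy uses the large deviation approach of [DLP], with a different uniqueness argument because the Yang–Yang action is not convex at high density.

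## 2 Asymptotic Bethe ansatz

### 2.1 Quantisation of the Toda chain

Let $N\ge2$, $g>0$, $p_j=-i\partial_{x_j}$ and $x_{N+1}=x_1$. The Hamiltonian is
$$\mathsf H=\frac12\sum_{j=1}^Np_j^2+g^2\sum_{j=1}^Ne^{x_j-x_{j+1}} .$$
Planck's constant has been absorbed into $g$. Put $\nu=-2\log g$. Shifting $x_j$ by $j\nu$ gives the chain with pair potential $e^{-r}$ and total length $N\nu$, so $\nu\in\mathbb R$ is the mean spacing.

The commuting Hamiltonians are the coefficients of
$$\mathsf t(\lambda)=\operatorname{tr}L_1(\lambda)\cdots L_N(\lambda),\qquad L_j(\lambda)=\begin{pmatrix}\lambda-p_j&ge^{x_j}\\-ge^{-x_j}&0\end{pmatrix}.$$
Let $\mathcal H_P$ be the Hilbert space of total momentum $P$, identified with $L^2$ of the hyperplane $\sum x_j=0$. The spectrum of $\mathsf H$ on $\mathcal H_P$ is discrete. Let $\mathcal S_P$ be the set of joint eigenvalues
$$t(\lambda)=\prod_{j=1}^N(\lambda-\tau_j),\qquad \sum_j\tau_j=P .$$
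These polynomials are real, and the energy is $\frac12\sum\tau_j^2$. We call the $\tau_j$ rapidities. Changing $P$ translates all of them by the same amount.

### 2.2 Baxter equation

**Definition 1.** A *decaying solution* for a real monic polynomial $t$ of degree $N$ is an entire function $Q\ne0$ which satisfies
$$g^N\big(i^NQ(\lambda+i)+i^{-N}Q(\lambda-i)\big)=t(\lambda)Q(\lambda)\tag{1}$$
and is $O(e^{-(N-1)\pi|\operatorname{Re}\lambda|/2})$ in the strip $|\operatorname{Im}\lambda|\le1$.

By Theorem 5 below, each $t\in\mathcal S_P$ has such a solution, unique up to scaling. Since $\overline{Q(\bar\lambda)}$ is a solution too, we take $Q$ real on the real axis.

### 2.3 Formulation of the asymptotic Bethe ansatz

**Theorem 1.** *Let $N\ge2$, $g>0$ and $P\in\mathbb R$.*

*(a) For every $t\in\mathcal S_P$, all zeros of $tQ$ are real and simple.*

*(b) Order the rapidities increasingly, and let $n_j$ be the number of zeros of $Q$ in $(\tau_j,\tau_{j+1})$. The map $t\mapsto n$ is a bijection from $\mathcal S_P$ to $\mathbb Z_{\ge0}^{N-1}$. The ground state has $n=0$.*

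Define the Bethe numbers $I_j$ by $I_{j+1}-I_j=n_j+1$ and $\sum I_j=0$. Let $\theta(x)=\nu x+2\arg\Gamma(1+ix)$, with the odd continuous branch. With Euler's constant $\gamma$,
$$\theta'(x)=\nu-2\gamma+2\int_0^\infty\frac{1-\cos sx}{e^s-1}\,ds .\tag{2}$$
The function $\theta'$ increases with $|x|$ and grows like $2\log|x|$, while $\theta''$ is bounded. The Bethe equations are
$$\sum_{k=1}^N\theta(b_j-b_k)=2\pi I_j\quad(j=1,\dots,N),\qquad\sum_jb_j=P.\tag{3}$$
A real solution is called *regular* if $x\mapsto\sum_k\theta(x-b_k)$ is increasing. We set
$$Y=2+4g,\qquad\kappa=\Big(\frac{2g}{1+4g}\Big)^{1/Y}<1 .$$

**Theorem 2.** *For every $g>0$ there are $N_0$ and $A$ such that the following holds for all $N\ge N_0$, all $P$ and all $n$. The equations (3) have exactly one regular solution, and the eigenstate with quantum numbers $n$ satisfies $\max_j|\tau_j-b_j|\le A\kappa^N$.*

**Theorem 3.** *For every $g>0$ there is exactly one pair consisting of a number $B>0$ and an even probability density $\rho_0$ on $[-B,B]$ with*
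$$2\pi\rho_0(x)=\int_{-B}^B\theta'(x-y)\rho_0(y)\,dy\qquad(|x|\le B).\tag{4}$$
*The ground state energy per particle on $\mathcal H_0$ converges to $\frac12\int x^2\rho_0(x)\,dx$ as $N\to\infty$.*

For a probability measure $\mu$ with finite second moment, put
$$z_\mu(x)=\frac1{2\pi}\int\theta(x-y)\,d\mu(y)+\int y\,d\mu(y),\qquad\sigma_\mu=z_\mu' .$$
A probability density $\rho$ with finite second moment is *admissible* if $\rho\le\sigma_\rho$. Its Yang–Yang entropy is
$$S(\rho)=\int\sigma_\rho\,\mathsf s(\rho/\sigma_\rho)\,dx,\qquad\mathsf s(p)=-p\log p-(1-p)\log(1-p).$$
Let $V$ be continuous, with $V(x)\ge c_1x^2-c_2$ for some $c_1>0$. The generalised Gibbs ensemble has partition function
$$\mathcal Z_N=\int dP\sum_{t\in\mathcal S_P}e^{-\sum_jV(\tau_j)} .$$
For $V=\beta x^2/2$ this equals $\sqrt{2\pi N/\beta}\,\operatorname{Tr}_{\mathcal H_0}e^{-\beta\mathsf H}$.

**Theorem 4.** *For every $g>0$,*
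$$\lim_{N\to\infty}\frac1N\log\mathcal Z_N=\max_{\rho\ \mathrm{admissible}}\Big(S(\rho)-\int V\rho\,dx\Big).$$
*The maximiser is unique. In this ensemble, the probability that $\frac1N\sum\delta_{\tau_j}$ lies outside a given weak neighbourhood of the maximiser is exponentially small in $N$.*

*Remark 1.* The thermodynamic Bethe ansatz equation of the physics literature is the formal Euler–Lagrange equation of this functional. We prove the variational statement and do not use that equation.

## 3 The SoV transformation

### 3.1 Separation of Variables

On $\mathbb R^{N-1}$ consider the Sklyanin measure
$$d\mu_{\rm Skl}(y)=\prod_{j<k}(y_j-y_k)\sinh\pi(y_j-y_k)\;d^{N-1}y .$$
Expansion in the eigenfunctions of the open chain with $N-1$ particles, suitably normalised, defines a unitary map $\mathsf S$ from $\mathcal H_P$ onto the symmetric functions in $L^2(d\mu_{\rm Skl})$; see [Ko]. The following is due to Gutzwiller, Sklyanin, Pasquier–Gaudin and Kharchev–Lebedev [Gu, Sk, PG, KL], with completeness proved by An [An]. It is summarised in [KT].

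**Theorem 5.** *The space $\mathcal H_P$ has an orthogonal basis of joint eigenfunctions of $\mathsf t(\lambda)$, and the joint eigenspaces are one-dimensional. A real monic polynomial $t$ of degree $N$, with zeros summing to $P$, belongs to $\mathcal S_P$ if and only if it has a decaying solution $Q$. For any such $Q$, the eigenfunction is $\mathsf S^{-1}\prod_{k=1}^{N-1}Q(y_k)$.*

The references state the decay in the sharper form $Q(x+is)=O(|x|^{N(|s|-1/2)}e^{-N\pi|x|/2})$. Lemma 1, whose proof does not use Theorem 5, shows that the two conditions are equivalent.

By unitarity, distinct $t,\tilde t\in\mathcal S_P$ satisfy
$$\int\prod_{k=1}^{N-1}Q(y_k)\tilde Q(y_k)\,d\mu_{\rm Skl}(y)=0.\tag{5}$$

### 3.2 The separated wave-function

Throughout this subsection $Q$ is a real decaying solution. The letter $A$ denotes constants that may change from line to line.

#### 3.2.1 Asymptotics

The function
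$$f(\lambda)=g^{iN\lambda}\prod_{k=1}^N\Gamma\big(-i(\lambda-\tau_k)\big)$$
satisfies $(ig)^Nf(\lambda+i)=t(\lambda)f(\lambda)$. Since $\sum\operatorname{Im}\tau_k=0$, Stirling's formula gives
$$|f(x+is)|\asymp|x|^{N(s-1/2)}e^{-N\pi|x|/2}\qquad(|x|\to\infty,\ s\text{ bounded}).\tag{6}$$

**Lemma 1.** *The entire function $h=Q/f$ is bounded on $\operatorname{Im}\lambda\ge0$. There is $C\neq0$ such that $h\to C$ as $|\lambda|\to\infty$, uniformly in each half-plane $\operatorname{Im}\lambda\ge\delta>0$.*

*Proof.* With $w(\lambda)=g^{2N}/(t(\lambda)t(\lambda+i))$, equation (1) reads
$$h(\lambda)=h(\lambda+i)+w(\lambda-i)h(\lambda-i).$$
Gutzwiller's semi-infinite determinant is
$$K(\lambda)=\sum_{M}\prod_{m\in M}\big(-w(\lambda+im)\big),$$
where $M$ runs over the finite sets of positive integers with no two consecutive elements. It is meromorphic and satisfies $K(\lambda-i)=K(\lambda)-w(\lambda)K(\lambda+i)$. It tends to $1$ as $|\lambda|\to\infty$ in $\operatorname{Im}\lambda\ge-1$.

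The two recursions show that
$$W(\lambda)=h(\lambda+i)K(\lambda)-w(\lambda)h(\lambda)K(\lambda+i)$$
has period $i$. It is holomorphic for large $\operatorname{Im}\lambda$, hence entire. By (6) and the decay of $Q$, it is $O(e^{\pi|\operatorname{Re}\lambda|})$ in $-1\le\operatorname{Im}\lambda\le0$. Its Fourier series in $e^{2\pi\lambda}$ therefore reduces to a constant $C$.

Let $0\le s\le1$ and let $|x|$ be large. Reality of $Q$ and (6) give
$$|h(x+i(s-1))|\asymp|x|^{2N(1-s)}\,|h(x+i(1-s))| .$$
Evaluating $W=C$ at $\lambda=x+i(s-1)$, we obtain
$$\big|h(x+is)-C/K(\lambda)\big|\le A|x|^{-2Ns}\,|h(x+i(1-s))| .$$
Combining the inequalities for $s$ and $1-s$ gives $|h(x+is)|\le A|C|$. Hence $C\ne0$, and $h(x+is)\to C$ uniformly for $\delta\le s\le1$.

Finally, $W=C$ has the form $h(\lambda+i)=C+o(1)+o(1)h(\lambda)$ as $|\lambda|\to\infty$ in the upper half-plane. Iterating upwards shows first that $h$ is bounded there, and then that $h(\lambda+i)\to C$. ∎

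#### 3.2.2 Reality of the zeros

**Proposition 1.** *All zeros of $tQ$ are real and simple. The function*
$$a(\lambda)=(-1)^N\frac{Q(\lambda-i)}{Q(\lambda+i)}$$
*is holomorphic in the upper half-plane, where $|a|<1$.*

*Proof.* By Lemma 1, $Q$ has order at most one, and has finitely many zeros in each half-plane $\operatorname{Im}\lambda\ge\delta>0$. It has infinitely many zeros, since it decays in both real directions. Hadamard's factorisation and reality give
$$|a(\lambda)|=\prod_{Q(u)=0}\frac{|\lambda-i-u|}{|\lambda+i-u|},\tag{7}$$
with conjugate zeros grouped together.

Suppose there is a non-real zero, and choose one, $u_0$, with maximal imaginary part. At $\lambda=u_0$ every factor in (7) is at most $1$, and the factor with $u=\bar u_0$ is smaller than $1$. But (1) gives $a(u_0)=-1$, a contradiction.

So the zeros of $Q$ are real, and (7) gives $|a|<1$ in the upper half-plane. Put $E(\lambda)=(ig)^NQ(\lambda+i)$. Then (1) becomes
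$$t\,Q=E\,(1+a),\tag{8}$$
so $t$ has no non-real zeros either. On the real axis $tQ=2\operatorname{Re}E$, and
$$\frac d{dx}\arg E(x)=-\sum_u\frac1{(x-u)^2+1}<0.\tag{9}$$
Hence the zeros of $tQ$ are simple. ∎

This proves Theorem 1(a).

#### 3.2.3 The counting function

**Lemma 2.** *For all real $x$ and all $y\ge\frac12$ we have $\sum_{m\ge0}|a(x+iy+im)|\le3Y\kappa^N$.*

*Proof.* Multiplying (8) at $\lambda$ and at $\lambda-i$ gives
$$a(\lambda)=\frac{g^{2N}\,(1+a(\lambda))(1+a(\lambda-i))}{t(\lambda)\,t(\lambda-i)} .$$
The zeros of $t$ are real, so for $y>1$
$$|a(x+iy)|\le\Big(\frac{2g}{y-1}\Big)^{2N}=\kappa^{2NY}\Big(\frac{Y-1}{y-1}\Big)^{2N}.\tag{10}$$
By (7),
$$-\log|a(x+iy)|=\frac12\sum_u\log\Big(1+\frac{4y}{(x-u)^2+(y-1)^2}\Big).\tag{11}$$
Let $\frac12\le y\le Y$. Then $(y-1)^2\le(Y-1)^2$, so by concavity of the logarithm each term of (11) is at least $y/Y$ times its value at $y=Y$. With (10) this gives $|a(x+iy)|\le\kappa^{2Ny}\le\kappa^N$.

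At most $Y+1$ terms of the sum in the lemma have height at most $Y$. By (10) the remaining terms add up to at most $Y\kappa^N$. ∎

Equation (8) says that $h(\lambda)=(1+a(\lambda))h(\lambda+i)$. Iterating it and using Lemma 1, we find for $\operatorname{Im}\lambda\ge-\frac12$
$$E(\lambda)=C\,i^Ne^{-iN\nu\lambda/2}\prod_{k=1}^N\Gamma\big(1-i(\lambda-\tau_k)\big)\prod_{m\ge1}\big(1+a(\lambda+im)\big).\tag{12}$$
From now on $Q$ is normalised by $|C|=1$. Put
$$Z(x)=\sum_k\theta(x-\tau_k),\qquad\epsilon_N=6\pi Y\kappa^N .$$

**Proposition 2.** *For every eigenstate the following holds.*

*(a) There is an increasing function $\zeta$ on $\mathbb R$ with $\zeta(\tau_j)=2\pi I_j$ and $|\zeta-Z|\le\epsilon_N$.*

*(b) If $N$ exceeds a bound depending only on $g$, then $Z'\ge N\log(1/\kappa)$ on $\mathbb R$.*

*(c) The spread $\tau_N-\tau_1$ is bounded in terms of $(I_N-I_1)/N$, uniformly in $N$ and locally uniformly in $g$.*

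*Proof.* (a) Let $\zeta=-2\arg E+\mathrm{const}$, with the constant fixed by $\sum_j\zeta(\tau_j)=0$. By (9), $\zeta$ increases by $2\pi$ between consecutive zeros of $tQ$. Thus $\zeta(\tau_j)=2\pi I_j$. By (12),
$$\zeta(x)-Z(x)=-2\sum_{m\ge1}\arg\big(1+a(x+im)\big)+\mathrm{const}.$$
As $|\arg(1+a)|\le\frac\pi2|a|$, the first term on the right is at most $\epsilon_N/2$ in modulus. So is the constant, because $\sum_jZ(\tau_j)=0$.

(b) Equations (9), (11) and (10) give
$$Y\zeta'(x)\ge-\log|a(x+iY)|\ge2NY\log(1/\kappa).$$
Once $\kappa^N\le\frac12$, the function $\sum_{m\ge1}\log(1+a(\lambda+im))$ is bounded by $6Y\kappa^N$ on $|\operatorname{Im}\lambda|\le\frac12$. Cauchy's estimate yields $|\zeta'-Z'|\le A\kappa^N$.

(c) By (a),
$$\sum_k\big[\theta(\tau_N-\tau_k)+\theta(\tau_k-\tau_1)\big]\le2\pi(I_N-I_1)+2\epsilon_N .$$
In each bracket both arguments are nonnegative, and one is at least half the spread. On $[0,\infty)$ the function $\theta$ is bounded below and tends to infinity. ∎

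## 4 Outline of the proof

It suffices to prove Theorem 1(b) for $P=0$. Fix $N$, and let $m_g(n)$ be the number of eigenvalues with quantum numbers $n$. It is finite by Proposition 2(c). Theorem 1(b) follows from two results, both proved in Section 5.

i) *(Invariance)* The numbers $m_g(n)$, and the quantum numbers of the ground state, do not depend on $g$.

ii) *(Dilute limit)* For each $n$ we have $m_g(n)=1$ when $g$ is small enough. For small $g$ the ground state has $n=0$.

We now deduce Theorem 2. Theorems 3 and 4 are proved in Section 6.

### 4.1 Uniqueness of regular solutions

Let $\Theta$ be the even primitive of $\theta$ with $\Theta(0)=0$, and let $\varsigma$ be a real signed measure of total mass zero. Formula (2) gives
$$\iint\theta'(x-y)\,d\varsigma\,d\varsigma=-2\int_0^\infty\frac{|\hat\varsigma(s)|^2}{e^s-1}\,ds,\tag{13}$$
provided $|\varsigma|$ has a finite first moment. If $\varsigma$ has compact support and $\int x\,d\varsigma=0$, integrating (2) twice gives
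$$\iint\Theta(x-y)\,d\varsigma\,d\varsigma=2\int_0^\infty\frac{|\hat\varsigma(s)|^2}{s^2(e^s-1)}\,ds.\tag{14}$$

**Lemma 3.** *Let $\mu,\tilde\mu$ be compactly supported probability measures with $z_\mu$ and $z_{\tilde\mu}$ nondecreasing. If the push-forwards $(z_\mu)_*\mu$ and $(z_{\tilde\mu})_*\tilde\mu$ agree, then $\mu=\tilde\mu$.*

*Proof.* Since $\theta$ is odd, $(z_\mu)_*\mu$ has the same mean as $\mu$. So $\mu$ and $\tilde\mu$ have a common mean $m$. Their quantile functions $X,\tilde X$ on $(0,1)$ satisfy $z_\mu(X)=z_{\tilde\mu}(\tilde X)=:\Xi$ almost everywhere.

The function $\Phi_\mu(x)=\frac1{2\pi}(\Theta*\mu)(x)+mx$ has derivative $z_\mu$ and is therefore convex. The same holds for $\tilde\mu$. Hence
$$\Phi_\mu(\tilde X)\ge\Phi_\mu(X)+\Xi\,(\tilde X-X),\qquad\Phi_{\tilde\mu}(X)\ge\Phi_{\tilde\mu}(\tilde X)+\Xi\,(X-\tilde X).$$
Add these and integrate over $(0,1)$. The result says that (14) is at most zero for $\varsigma=\mu-\tilde\mu$. Thus $\varsigma=0$. ∎

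### 4.2 Accuracy of the Bethe equations

*Proof of Theorem 2.* Uniqueness is Lemma 3, applied to the empirical measures of two regular solutions.

For existence, take the eigenstate with quantum numbers $n$, which exists by Theorem 1. The solutions of (3) are the critical points of
$$\mathcal A(b)=\sum_{j<k}\Theta(b_j-b_k)-2\pi\sum_jI_jb_j$$
on the hyperplane $\sum b_j=P$. By Proposition 2(a), the gradient at $b=\tau$ has norm at most $\sqrt N\epsilon_N$.

Let $c=\log(1/\kappa)$ and $\sum v_j=0$. By (13) and Proposition 2(b), the Hessian at $\tau$ satisfies
$$\sum_jZ'(\tau_j)v_j^2-\sum_{j,k}\theta'(\tau_j-\tau_k)v_j v_k\ge cN|v|^2 .$$
At distance $r$ from $\tau$ the Hessian changes by at most $2r\|\theta''\|_\infty N|v|^2$. It is thus at least $cN/2$ on a ball whose radius depends only on $g$.

For large $N$ this ball contains a critical point $b$ with $|b-\tau|\le A\kappa^N$. The solution $b$ is regular, because replacing $\tau$ by $b$ changes $Z'$ by at most $AN\kappa^N$. ∎

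## 5 Variation of the coupling

In this section $N$ is fixed, $P=0$, and the dependence on $g$ is displayed where needed.

### 5.1 Invariance

**Lemma 4.** *Let $g_k\to g>0$, and let $t_k\in\mathcal S_0(g_k)$ have bounded energies. Then a subsequence converges to some $t\in\mathcal S_0(g)$, and along it $t_k$ eventually has the quantum numbers of $t$. Two convergent sequences $t_k$ and $\tilde t_k$ with $t_k\ne\tilde t_k$ have different limits.*

*Proof.* The rapidities are real, hence bounded, so we may assume $t_k\to t$. Since the zeros of $Q_k$ are real, $|Q_k(x+is)|\le|Q_k(x+i)|$ for $|s|\le1$. Then (12) and Lemma 2 give, uniformly in $k$,
$$|Q_k(x+is)|\le A(1+|x|)^{N/2}e^{-N\pi|x|/2}\qquad(|s|\le1).\tag{15}$$
Equation (1) extends this to bounds on all compact sets. A subsequence of $Q_k$ therefore converges locally uniformly to a solution $Q$ of (1) obeying (15).

By (10) and (12), $|Q_k(iy)|$ is bounded away from zero for a fixed large $y$. So $Q\neq0$, and Theorem 5 shows that $t\in\mathcal S_0(g)$. The zeros of $t_kQ_k$ and of $tQ$ are real and simple, so Hurwitz's theorem shows that the quantum numbers eventually agree.

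Suppose that $\tilde t_k\ne t_k$ also converges to $t$. Along a subsequence, $\tilde Q_k$ converges to a nonzero multiple of $Q$. The density of $\mu_{\rm Skl}$ is at most a polynomial times $\exp((N-2)\pi\sum|y_j|)$. So (15) allows us to pass to the limit in (5). We obtain $\int\prod_jQ(y_j)^2\,d\mu_{\rm Skl}=0$, which is absurd. ∎

*Proof of i).* Fix $g$ and $n$. By Proposition 2(c), there is a number $\mathcal E$ exceeding the energy of every state with quantum numbers $n$, for all couplings near $g$. Choose it outside the spectrum of $\mathsf H(g)$.

The eigenvalues of $\mathsf H$ are continuous in $g$ by the min–max principle. So if $g_k\to g$, the number $d$ of states with energy below $\mathcal E$ is the same at $g_k$ and at $g$ for large $k$. By Lemma 4, along a subsequence the $d$ states at $g_k$ converge to $d$ distinct states at $g$, with the same quantum numbers. These are all the states below $\mathcal E$. Hence $m_g(n)$ is locally constant, and so constant.

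The lowest eigenvalue of $\mathsf H$ is simple by the Perron–Frobenius theorem. Ground states therefore converge to the ground state, and its quantum numbers are constant too. ∎

### 5.2 Dilute limit

*Proof of ii).* Let $g\to0$. Then $\ell=N\nu\to\infty$, $\kappa\to0$ and $\epsilon_N\to0$. Write $k_j(n)=2\pi I_j$.

Consider states with fixed quantum numbers $n$. Since $\theta'\ge\nu-2\gamma$, Proposition 2(a) first gives $\tau_j=O(1/\ell)$, and then
$$\ell\tau_j\to k_j(n).\tag{16}$$
Conversely, whenever the $\ell\tau_j$ stay bounded, it gives $2\pi I_j=\ell\tau_j+o(1)$.

*At most one state.* By (12), $E(y/\ell)=Ci^Ne^{-iy/2}(1+o(1))$, locally uniformly for $y\in\mathbb C$. By (1),
$$q(y):=\ell^{-N}Q(y/\ell)=\frac{E(y/\ell)+\overline{E(\bar y/\ell)}}{\prod_j(y-\ell\tau_j)} .$$
The numerator vanishes at $\ell\tau_1$. So, after a choice of sign, $q$ converges locally uniformly to
$$q_n(y)=\frac{2\sin\big((y-k_1)/2\big)}{\prod_j(y-k_j)} .$$
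For real $y$, the same formula and (12) give
$$|q(y)|^2\le A(1+|y|)^{-2N}(1+|y|/\ell)^Ne^{-N\pi|y|/\ell}.$$

In the rescaled variables the density of $\mu_{\rm Skl}$ is proportional to
$$\prod_{j<k}(y_j-y_k)\,\frac\ell\pi\sinh\frac{\pi(y_j-y_k)}\ell\ \le\ \prod_{j=1}^{N-1}(1+|y_j|)^{2(N-2)}e^{(N-2)\pi|y_j|/\ell}.$$
Suppose that two distinct states had quantum numbers $n$ for a sequence $g\to0$. The rescaled integrand of (5) would be dominated by $A\prod_j(1+|y_j|)^{-4}$. In the limit we would get
$$\int\prod_{j}q_n(y_j)^2\prod_{j<k}(y_j-y_k)^2\,d^{N-1}y=0,$$
which is false. Hence $m_g(n)\le1$ for small $g$.

*At least one state.* In the coordinates $v_j=(x_j+j\nu)/\ell$, with $v_{N+1}=v_1+1$, we have
$$\ell^2\mathsf H=-\tfrac12\Delta_v+\ell^2\sum_je^{-\ell(v_{j+1}-v_j)} .$$
The potential tends to zero on compact subsets of the simplex $v_1<\dots<v_N<v_1+1$, taken modulo translations. The functions $\det(e^{ik_j(n)v_l})_{j,l}$ are mutually orthogonal Dirichlet eigenfunctions of $-\frac12\Delta$ on this simplex, with eigenvalues $\frac12|k(n)|^2$.

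Choose $\mathcal E$ different from all these values, and let $\mathcal N$ be the finite set of $n$ with $\frac12|k(n)|^2<\mathcal E$. Approximate the determinants in $H^1$ by compactly supported functions. The min–max principle then shows that $\ell^2\mathsf H$ has at least $|\mathcal N|$ eigenvalues below $\mathcal E$ for small $g$.

For these states the $\ell\tau_j$ are bounded, so their quantum numbers lie in $\mathcal N$ for small $g$. Each element of $\mathcal N$ occurs at most once, so each occurs exactly once.

Finally, $n=0$ is the unique minimiser of $|k(n)|^2$. Choosing $\mathcal E$ with $\mathcal N=\{0\}$ identifies the ground state. ∎

## 6 Thermodynamic limit

We now fix $g$ and let $N\to\infty$. To an eigenstate with momentum $P$ we attach the points $\xi_j=(I_j+P)/N$ and the measures
$$\mu_N=\frac1N\sum_j\delta_{\tau_j},\qquad\omega_N=\frac1N\sum_j\delta_{\xi_j}.$$
The set $\{N\xi_j\}$ has the form $J+s$, with $J\subset\mathbb Z$, $|J|=N$ and $s\in[0,1)$. By Theorem 1, eigenstates correspond bijectively to such pairs $(J,s)$, and
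$$\mathcal Z_N=\int_0^1ds\sum_J\exp\Big(-N\int V\,d\mu_N\Big).$$
Proposition 2(a) reads
$$|z_{\mu_N}(\tau_j)-\xi_j|\le\epsilon_N/N.\tag{17}$$

If $\rho$ is admissible, $\sigma_\rho$ is nonnegative and real-analytic, and tends to infinity with $|x|$. So $z_\rho$ is a homeomorphism of $\mathbb R$. The push-forward $(z_\rho)_*\rho$ has a density $\omega_\rho\le1$, and
$$\omega_\rho\circ z_\rho=\rho/\sigma_\rho,\qquad S(\rho)=\int\mathsf s(\omega_\rho)\,d\xi .$$

**Lemma 5.** *Consider eigenstates with $N\to\infty$ such that $\mu_N$ has bounded second moments and converges weakly to $\mu$. Then $\mu$ has an admissible density $\rho$, and $\omega_N\to\omega_\rho$ weakly.*

*Proof.* Since $\theta(x)=O(1+|x|^{3/2})$, we have $z_{\mu_N}\to z_\mu$ locally uniformly. By (17), $\omega_N\to(z_\mu)_*\mu$.

The function $\zeta$ gains at least $2\pi$ between consecutive rapidities. In the limit this gives $z_\mu(y)-z_\mu(x)\ge\mu((x,y))$ for $x<y$. So $\mu$ has a density bounded by $\sigma_\mu$. ∎

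### 6.1 Ground state

*Proof of Theorem 3.* For the ground state, $\omega_N$ converges to the uniform density on $[-\frac12,\frac12]$. By Proposition 2(c), the rapidities stay in a fixed compact set. Lemmas 5 and 3 show that $\mu_N$ converges to the unique compactly supported admissible density $\rho_0$ with $\omega_{\rho_0}=1_{[-1/2,1/2]}$.

By uniqueness $\rho_0$ is even. It equals $\sigma_{\rho_0}$ on the interval $[-B,B]=z_{\rho_0}^{-1}([-\frac12,\frac12])$ and vanishes outside it. This gives (4) and the limit of the energy.

Conversely, let $\rho$ be an even probability density solving (4) for some $B$. Then $\sigma_\rho(\pm B)\ge0$, and $\sigma_\rho$ increases with $|x|$ outside $[-B,B]$ because $\theta'$ does. So $\rho$ is admissible with $\omega_\rho=1_{[-1/2,1/2]}$, and $\rho=\rho_0$. ∎

### 6.2 Free energy

We need the standard count of configurations of a lattice gas.

**Lemma 6.** *Let $\omega\le1$ be a probability density with finite first moment, and put $\Sigma=\int\mathsf s(\omega)$. The following hold uniformly in $s$.*

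*(a) Given $R,\eta>0$, there is a weak neighbourhood $U$ of $\omega$ such that, for large $N$, at most $e^{N(\Sigma+\eta)}$ sets $J$ satisfy $\omega_N\in U$ and $\int|\xi|\,d\omega_N\le R$.*

*(b) If $\omega$ has compact support, there are families of $e^{N(\Sigma-o(1))}$ sets $J$ on which $\omega_N\to\omega$ uniformly, with all $\xi_j$ in a fixed compact set.*

*Proof.* Divide a large interval into cells $D$, and let $\bar\omega_D$ be the average of $\omega$ over $D$. A cell contains $N|D|+O(1)$ lattice points. By Stirling's formula, there are $\exp(N\sum|D|\,\mathsf s(\bar\omega_D)+o(N))$ ways to occupy $N|D|\bar\omega_D+o(N)$ of them in each cell.

The sum $\sum|D|\,\mathsf s(\bar\omega_D)$ converges to the integral of $\mathsf s(\omega)$ over the interval as the mesh tends to zero. Letting the mesh decrease slowly with $N$ proves (b).

For (a), choose the interval and $U$ so that at most $\delta N$ points lie outside the interval. These points satisfy $\sum|\xi_j|\le RN$, and the sum of $e^{-\delta|\xi|}$ over the lattice is at most $3N/\delta$. The number of ways to choose them is therefore at most
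$$e^{\delta RN}\sum_{m\le\delta N}\frac{(3N/\delta)^m}{m!}\le e^{\delta RN}\Big(\frac{3e}{\delta^2}\Big)^{\delta N},$$
which is below $e^{\eta N/2}$ for small $\delta$. Now take the mesh, and then $U$, small enough. ∎

*Proof of Theorem 4.* Put $F(\rho)=S(\rho)-\int V\rho$ for admissible $\rho$, and $F=-\infty$ for all other measures. Let $F^*=\sup F$.

*Tails.* By (17), $\sum|\xi_j|\le A\sum(1+\tau_j^2)$. Hence, for some $c_3>0$,
$$\sum_jV(\tau_j)\ge\frac{c_1}2\sum_j\tau_j^2+c_3\sum_j|\xi_j|-AN .$$
Moreover $\sum_Je^{-c_3\sum|\xi_j|}\le(AN)^N/N!$. So the states with $\int x^2d\mu_N\ge R$ contribute at most $e^{N(A-c_1R/2)}$ to $\mathcal Z_N$. We may thus restrict to the weakly compact set $\mathcal P_R$ of probability measures with second moment at most $R$, for large $R$.

*Local upper bound.* Let $\mu\in\mathcal P_R$ and $M>F(\mu)$. We claim that $\mu$ has a neighbourhood in $\mathcal P_R$ whose states contribute at most $e^{NM}$ for large $N$.

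If $\mu$ is not admissible, Lemma 5 shows that some neighbourhood contains no states for large $N$. If $\mu$ is admissible, Lemma 5 shows that the states in a small neighbourhood have $\omega_N$ in any prescribed neighbourhood of $\omega_\mu$ for large $N$. The claim then follows from Lemma 6(a) and the lower semicontinuity of $\int V\,d\mu$.

A finite covering of $\mathcal P_R$ gives $\limsup\frac1N\log\mathcal Z_N\le F^*$.

*Lower bound.* First let $\rho$ be admissible with compact support. Apply Lemma 6(b) to $\omega_\rho$. For the corresponding eigenstates, the rapidities stay in a fixed compact set by Proposition 2(c). By Lemmas 5 and 3, every limit of $\mu_N$ equals $\rho$. Thus $\int V\,d\mu_N\to\int V\rho$ uniformly on these families, and
$$\liminf\tfrac1N\log\mathcal Z_N\ge F(\rho).$$

It remains to show that compactly supported densities suffice to approach $F^*$. Since $\theta'\to\infty$, the uniform density $\rho_*$ on a sufficiently long interval satisfies $\sigma_{\rho_*}-\rho_*\ge1$. The functional $S$ is concave, because $\sigma\,\mathsf s(\rho/\sigma)$ is jointly concave and $\sigma_\rho$ is linear in $\rho$. Mixing with a small multiple of $\rho_*$, we may therefore assume $\sigma_\rho-\rho\ge\eta>0$ and $\int V\rho<\infty$.

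Let $\rho^L$ be the normalised restriction of $\rho$ to $[-L,L]$. For $|x|\le L$, the discarded part contributes at most $\frac1{2\pi}\int_{|y|>L}\theta'(2y)\rho(y)\,dy$ to $\sigma_\rho(x)$, and this tends to zero. For $|x|>L$, the function $\sigma_{\rho^L}$ increases with $|x|$. So $\rho^L$ is admissible for large $L$, and Fatou's lemma gives $\liminf F(\rho^L)\ge F(\rho)$.

We conclude that $\frac1N\log\mathcal Z_N\to F^*$. This number is finite by the tail estimate.

*The maximiser.* By the local upper bound, a compact subset of $\mathcal P_R$ containing no maximiser contributes an exponentially small fraction of $\mathcal Z_N$. Applied to $\mathcal P_R$ itself, this shows that a maximiser exists. It also gives the concentration statement, once uniqueness is known.

Let $\rho$ and $\tilde\rho$ be maximisers. The function $\sigma\,\mathsf s(\rho/\sigma)$ is strictly concave except along rays. Hence $\rho/\sigma_\rho=\tilde\rho/\sigma_{\tilde\rho}=:\vartheta$ almost everywhere. The difference $\varsigma=\rho-\tilde\rho$ then satisfies $\varsigma=\frac1{2\pi}\vartheta\cdot(\theta'*\varsigma)$, so
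$$\int\varsigma\,(\theta'*\varsigma)\,dx=\frac1{2\pi}\int\vartheta\,(\theta'*\varsigma)^2\,dx\ge0 .$$
Comparison with (13) gives $\varsigma=0$. ∎

## References

[AT] F. Ambrosino, J. Teschner, *Analytic Langlands correspondence from separation of variables*, arXiv:2510.06991.

[An] D. An, *Complete set of eigenfunctions of the quantum Toda chain*, Lett. Math. Phys. 87 (2009).

[DKKMT] H. Duminil-Copin, K. K. Kozlowski, D. Krachun, I. Manolescu, T. Tikhonovskaia, *On the six-vertex model's free energy*, arXiv:2012.11675.

[DLP] T. C. Dorlas, J. T. Lewis, J. V. Pulé, *The Yang–Yang thermodynamic formalism and large deviations*, Commun. Math. Phys. 124 (1989).

[FF] M. Fowler, H. Frahm, *Quantization conditions for the periodic Toda chain: inadequacy of Bethe-ansatz methods*, Phys. Rev. B 39 (1989).

[GM] A. Guionnet, R. Memin, *Large deviations for Gibbs ensembles of the classical Toda chain*, Electron. J. Probab. 27 (2022).

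[Gu] M. C. Gutzwiller, *The quantum mechanical Toda lattice, I, II*, Ann. Phys. 124 (1980) and 133 (1981).

[HM] M. Hader, F. G. Mertens, *Thermodynamics of the quantum Toda lattice*, J. Phys. A 19 (1986).

[KBI] V. E. Korepin, N. M. Bogoliubov, A. G. Izergin, *Quantum Inverse Scattering Method and Correlation Functions*, Cambridge University Press, 1993.

[KL] S. Kharchev, D. Lebedev, *Integral representation for the eigenfunctions of a quantum periodic Toda chain*, Lett. Math. Phys. 50 (1999).

[Ko] K. K. Kozlowski, *Unitarity of the SoV transform for the Toda chain*, Commun. Math. Phys. 334 (2015).

[KT] K. K. Kozlowski, J. Teschner, *TBA for the Toda chain*, arXiv:1006.2906.

[NS] N. Nekrasov, S. Shatashvili, *Quantization of integrable systems and four dimensional gauge theories*, arXiv:0908.4052.

[PG] V. Pasquier, M. Gaudin, *The periodic Toda chain and a matrix generalization of the Bessel function recursion relations*, J. Phys. A 25 (1992).

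[Sk] E. K. Sklyanin, *The quantum Toda chain*, Lecture Notes in Physics 226 (1985).

[Sm] F. A. Smirnov, *Structure of matrix elements in the quantum Toda chain*, J. Phys. A 31 (1998).

[Sp] H. Spohn, *Hydrodynamic Scales of Integrable Many-Body Systems*, World Scientific, 2024.

[SS] R. Siddharthan, B. S. Shastry, *Quantizing the Toda lattice*, Phys. Rev. B 55 (1997).

[Su] B. Sutherland, *A brief history of the quantum soliton with new results on the quantization of the Toda lattice*, Rocky Mountain J. Math. 8 (1978).

[YY] C. N. Yang, C. P. Yang, *Thermodynamics of a one-dimensional system of bosons with repulsive delta-function interaction*, J. Math. Phys. 10 (1969).
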